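\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbC}{\mathbb C}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caE}{\mathcal E}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\title{A Gap Makes Finite-Size Corrections Exponentially Small in One and Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the principle that a gapped quantum spin system with periodic boundary conditions reaches its thermodynamic limit exponentially fast. It has been verified for solvable models, in perturbative regimes, and under the hypothesis of a gapped path of Hamiltonians. We derive it from the gap alone, for every translation invariant finite-range interaction on $\bbZ$ or $\bbZ^2$ with a unique ground state on large rings or tori. The ground states converge, and local expectation values and the total energy have corrections $O(\e^{-cL})$ at side length $L$. The same holds for several low-lying states that are told apart by a local order parameter, and their energy splitting is then exponentially small. The proof uses the exponentially local, non-unitary transformations of \cite{HMNS,DS}, together with the entanglement bounds of \cite{H07} and \cite{OA1}, to rebuild a ground state on a torus of another size.
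\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the dependence of gapped ground states on the size of the system. We place a translation invariant finite-range interaction on a ring or torus of side $L$, and suppose that the gap above the ground state stays open as $L$ grows. It is commonly taken for granted that local quantities then differ from their infinite-volume values by $O(\e^{-cL})$, and numerical extrapolations rely on this. The elementary general facts are much weaker. The energy per site converges with an error $O(1/L)$, and the ground states converge along a subsequence.

The exponential law goes back, for massive field theories, to L\"uscher \cite{Lu}. On the lattice it is known when the ground state is under explicit control, as for matrix product states \cite{FNW} or within the reach of cluster expansions \cite{BK,Y}. Wang and Hazzard \cite{WH} bound finite-size errors for general interactions, assuming that the Hamiltonians being compared are joined by a uniformly gapped path. Watanabe's theorem on twisted boundary conditions \cite{W} has a hypothesis of the same type. For the low-lying states that accompany symmetry breaking, general variational arguments give a splitting $O(1/\text{volume})$ \cite{KT}. To our knowledge the exponential law has not been derived from the gap alone. The difficulty is that a change of size alters the Hamiltonian all along a closed cut, and no gapped path is available. Ground states at different sizes can indeed be unrelated, as the size-driven transitions of \cite{BCLPW} show.

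We prove the exponential law in dimensions one and two. Our main result, Theorem \ref{thm: main} in Section \ref{sec: main}, compares two tori that have one side in common. If each has a unique gapped ground state, then these states agree locally up to an exponentially small error. Nothing is assumed about any other Hamiltonian. Section \ref{sec: applications} has two consequences. For unique ground states, the thermodynamic limit exists and is approached exponentially fast (Theorem \ref{thm: unique}). For finitely many low-lying states with a local order parameter, the same holds for each pure phase, and a sufficiently small splitting is automatically exponentially small (Theorem \ref{thm: broken}).

The basic tool comes from De Roeck and Sch\"utz \cite{DS}, who build on \cite{H07,HMNS}. On an eigenvector of a locally modified Hamiltonian, a Gaussian average of the dynamics acts as a local operator. This operator is not unitary, but it reproduces the ground state projection with exponential accuracy, and it can be combined with exponential clustering. We use it to turn a sublinear bound on mutual information into an exponentially small one. A reduction of this kind also appears in \cite[Section 3]{OA2}, and we do not claim it as new. We then assemble pieces of the ground state into a state on a torus of any other length. Patching by recovery channels is familiar from \cite{BrKa}, and growing a gapped system by local operations from \cite{SM}. The new step is to do this in both directions between two tori. The variational principle then matches the two energy densities, and the gap identifies the states.

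The dimension enters only through the sublinear bound. For chains this is Hastings' area law \cite{H07}. In two dimensions it is an estimate from the recent preprint \cite{OA1}, on which our two-dimensional statements therefore depend. We do not treat higher dimensions or topological degeneracy, for which we lack such a bound. Finally, Section \ref{sec: examples} shows by simple examples that the exponential rate is optimal, that a single gapped size is not enough, and that open boundary conditions behave differently.

\section{Setup}

Our volumes are tori $\Lambda=\bbZ_N\times\bbZ_L$, which we call $N\times L$. They consist of $L$ \emph{rows} of $N$ sites each. A chain is the case $N=1$. A \emph{slab} is a set of consecutive rows. We use the sup-distance $d$ and write $X_\ell=\{x: d(x,X)\le \ell\}$.

Each site carries $\bbC^q$. A Hamiltonian $H=\sum_{x\in\Lambda}\Phi_x$ is \emph{local} if $\Phi_x$ is self-adjoint, is supported within distance $r$ of $x$, and has norm at most $J$. It is \emph{translation invariant} if the $\Phi_x$ are the translates of one operator $\Phi_0$ given on $\bbZ^\nu$, $\nu\in\{1,2\}$. This operator is the same for all tori, whose $\nu$ nontrivial sides are taken larger than $2r$. We write $E(N,L)$ for the ground state energy and $e(N,L)=E(N,L)/NL$. For every interaction, $e(1,L)$, respectively $e(L,L)$, converges to the ground state energy density $e_\infty$.

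The constants $C,c>0$ may change from line to line. They depend only on $q,r,J$, the gap $\gamma$, and a bound $\Theta\geq1$ on aspect ratios, and never on the side lengths. Bounds of the form $C\e^{-c\ell}$ are trivial for bounded $\ell$, so in proving them we take $\ell$ large.

\subsection{Lieb--Robinson Bounds and Clustering}

Let $\tau_t(A)=\e^{itH}A\e^{-itH}$, and let $\partial X$ be the set of sites of $X$ within distance $2r$ of its complement. The following bounds are standard \cite{LR,NS}.

\begin{theorem}\label{thm: LR}
There are $\mu,v>0$ such that, for $A,B$ with disjoint supports $X,Y$,
\begin{equation}\label{eq: LR}
\norm{[A,\tau_t(B)]}\le C\norm A\norm B\min\{|\partial X|,|\partial Y|\}\,\e^{-\mu d(X,Y)}\bigl(\e^{v|t|}-1\bigr).
\end{equation}
If $\tau_t^\ell$ is generated by the terms of $H$ supported in $X_\ell$, then
\begin{equation}\label{eq: LRloc}
\norm{\tau_t(A)-\tau^\ell_t(A)}\le C|X|\norm A\,\e^{v|t|-\mu\ell}.
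\end{equation}
\end{theorem}

The bound \eqref{eq: LR} also holds for two uncoupled copies of the system, if sites in different copies are regarded as infinitely distant. We shall use the Gaussian
\begin{equation}\label{eq: Gauss}
g_\ell(t)=(2\pi\ell)^{-1/2}\e^{-t^2/2\ell},\qquad \int g_\ell(t)\,\e^{it\omega}\,\d t=\e^{-\ell\omega^2/2},
\end{equation}
and the cutoff time $T_\ell=\mu\ell/4v$. The integral of $(1+|t|)g_\ell(t)$ over $|t|>T_\ell$ is at most $C\e^{-c\ell}$.

We need exponential clustering for a band of low-lying states. We recall the argument of \cite{HK}; see also \cite{BDFW}.

\begin{lemma}\label{lem: cluster}
Suppose that the $D$ lowest eigenvalues of $H$ lie in $[E,E+\gamma/4]$ and all others in $[E+\gamma,\infty)$. Let $P$ project onto the former. For $A,B$ as above,
\begin{equation}
\norm{PA(1-P)BP}\le CD\norm A\norm B\min\{|\partial X|,|\partial Y|\}\,\e^{-c\,d(X,Y)}.
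\end{equation}
The same holds for two uncoupled copies.
\end{lemma}

\begin{proof}
Put $\ell=d(X,Y)$ and
\[
B^+=\frac B2+\frac1{2\pi i}\,\mathrm{p.v.}\!\int \e^{-t^2/2\ell}\,\e^{-i\gamma t/2}\,\tau_t(B)\,\frac{\d t}t .
\]
The matrix element of $B^+$ from energy $E_n$ to energy $E_m$ is that of $B$ times $\theta(\sqrt\ell\,(E_m-E_n-\gamma/2))$, where $\theta$ is the standard normal distribution function. Acting on each of the $D$ low eigenvectors, we see that $B^+P-(1-P)BP$ and $PB^+$ have norm at most $D\norm B\e^{-c\ell}$. Up to such errors, $PA(1-P)BP=P[A,B^+]P$. Bound the commutator by \eqref{eq: LR} for $|t|\le T_\ell$, and by the Gaussian factor for $|t|>T_\ell$.
\end{proof}

\subsection{Gapped Tori and Mutual Information}

We call $H$ \emph{uniquely gapped} if its lowest eigenvalue is simple and lies at least $\gamma$ below the rest of the spectrum. We then write $\psi$ for the ground state and $\rho_X$ for its restriction to $X$. The mutual information is $I(X:Y)=S(\rho_X)+S(\rho_Y)-S(\rho_{XY})$. The following is our only input on entanglement.

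\begin{theorem}[\cite{H07,OA1}]\label{thm: collar}
There is $\epsilon>0$ such that the following holds for every uniquely gapped local Hamiltonian on $N\times L$. If $N\le s$ and $X$ is a slab of at most $s$ rows, then
\begin{equation}
I(X:\Lambda\setminus X_w)\le Cs^{1-\epsilon}\qquad\text{for all } w\ge Cs^{1-\epsilon}.
\end{equation}
\end{theorem}

The cited results concern open boundary conditions, so we explain the reduction. Fold the torus along a reflection of $\bbZ_L$ that maps $X$ to itself, and along any reflection of $\bbZ_N$. The result is an open rectangle with at most four spins per site. Fill up each site to four spins with uncoupled spins in a field. The folded Hamiltonian is local and uniquely gapped, with constants controlled by the original ones. The slab $X$ is the preimage of a rectangle $Q$, and $X_w$ is the preimage of $Q_w$.

For $N=1$, the area law \cite{H07} gives $I\le 2S(\rho_X)\le C$. For general $N$ we use the sublinear collar bound of \cite[Section 9]{OA1}, whose hypotheses are also recorded in \cite[Section 3.1]{OA2}. We take a single rectangle as the template and the whole domain as the cut set. The bound then states that, for a uniquely gapped finite-range Hamiltonian on a finite induced subgraph of $\bbZ^2$, a rectangle $Q$ of diameter at most $s$ has mutual information at most $Cn^{1-\epsilon}$ with the complement of $Q_{\lfloor n^{1-\epsilon}\rfloor}$. Here $s$ is large, $n$ is a fixed multiple of $s$, $\epsilon=10^{-5}$, and the constants do not depend on the domain.

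\section{Main Result}\label{sec: main}

\subsection{Decoupling Across a Slab}

In this subsection $H$ is local and uniquely gapped, but need not be translation invariant. We subtract a constant so that $H\psi=0$, and put $P=|\psi\rangle\langle\psi|$. The first lemma is the construction of \cite{HMNS,DS}, stated for approximate eigenvectors.

\begin{lemma}\label{lem: local}
Let $V$ be self-adjoint with support $K$, let $\kappa$ be real, and let $\caK$ be an auxiliary Hilbert space. Suppose that a unit vector $\varphi\in\caH_\Lambda\otimes\caK$ satisfies $\norm{(H-V-\kappa)\varphi}\le\varepsilon$. For every $\ell\ge1$ there is an operator $R$ supported in $K_\ell$, with $\norm R\le1$, such that
\begin{equation}
\norm{P\varphi-R\varphi}\le C\ell\varepsilon+C\bigl(1+|K|\norm V\bigr)\e^{-c\ell}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq: Gauss} and the gap, $P$ differs from $\int_{|t|\le T_\ell}g_\ell(t)\e^{itH}\d t$ by at most $C\e^{-c\ell}$. Put $\Gamma_t=\e^{itH}\e^{-it(H-V-\kappa)}$. Then $\norm{\e^{itH}\varphi-\Gamma_t\varphi}\le|t|\varepsilon$ and
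\[
\partial_t\Gamma_t=i\bigl(\tau_t(V)+\kappa\bigr)\Gamma_t,\qquad\Gamma_0=1.
\]
Let $\Gamma^\ell_t$ solve this equation with $\tau^\ell_t(V)$ in place of $\tau_t(V)$. It is unitary and supported in $K_\ell$. By Duhamel's formula and \eqref{eq: LRloc}, $\norm{\Gamma_t-\Gamma_t^\ell}\le C|K|\norm V\e^{-c\ell}$ for $|t|\le T_\ell$. Take $R=\int_{|t|\le T_\ell}g_\ell(t)\Gamma_t^\ell\,\d t$.
\end{proof}

Since the error is exponentially small, the lemma remains useful when $P\varphi$ is itself exponentially small at a lower rate. The next proposition exploits this. It is important that its bound does not involve $|\Lambda|$.

\begin{proposition}\label{prop: decouple}
Let $X\subset\Lambda$, let $a,w\ge1$ be integers, and put $Y=\Lambda\setminus X_{2a+w}$. Then
\begin{equation}
\norm{\rho_{XY}-\rho_X\otimes\rho_Y}_1\le C|X_{a+w}|^2\exp\bigl(I(X_a:\Lambda\setminus X_{a+w})-ca\bigr).
\end{equation}
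\end{proposition}

\begin{proof}
Write $A=X_a$, $B=X_{a+w}\setminus X_a$, $F=\Lambda\setminus X_{a+w}$ and $I=I(A:F)$. Every path from $A$ to $F$ meets $B$. We may assume that $Y\neq\emptyset$ and that $\ell=\lfloor a/5\rfloor\ge10r$. In this proof, ``small'' means bounded by $C|X_{a+w}|^2\e^{-c\ell}$. Powers of $\ell$ are absorbed by decreasing $c$.

\emph{A decoupled vector.} Let $\Psi=\psi\otimes\psi$ be the ground state of two uncoupled copies. Its restriction to $A$ in the first copy and $F$ in the second is $\rho_A\otimes\rho_F$. The fidelity obeys $\norm{\sqrt\rho\sqrt\sigma}_1\ge\e^{-S(\rho\Vert\sigma)/2}$, where $S(\rho\Vert\sigma)$ is the relative entropy. So the fidelity of $\rho_{AF}$ and $\rho_A\otimes\rho_F$ is at least $\e^{-I/2}$. By Uhlmann's theorem \cite{U}, there is a unitary $W$ from the remaining tensor factors of the two copies onto $\caH_B\otimes\caK$ such that $\varphi=W\Psi\in\caH_\Lambda\otimes\caK$ satisfies
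\begin{equation}\label{eq: overlap}
p:=\norm{P\varphi}^2\ge\e^{-I}.
\end{equation}
The restrictions of $\varphi$ to $A$ and to $F$ are $\rho_A$ and $\rho_F$.

\emph{Splitting the Hamiltonian.} As in \cite{H07}, we show that $\varphi$ is almost an eigenvector of a Hamiltonian that differs from $H$ only near $B$. Let $H_A$ be the sum of the $\Phi_x$ with $x\in A$ and $d(x,B)>2\ell$. The commutator $[H,H_A]$ has norm at most $C|B_{3\ell}|$. It is supported on sites of $A$ whose distance to $B$ is within $5r$ of $2\ell$. Put
\[
G_A=\int g_\ell(t)\bigl(H_A-\tau_t(H_A)\bigr)\d t=-\int g_\ell(t)\int_0^t\tau_u\bigl(i[H,H_A]\bigr)\,\d u\,\d t .
\]
With $\kappa_A=\av{\psi,H_A\psi}$, \eqref{eq: Gauss} gives
\[
(H_A-G_A-\kappa_A)\psi=\e^{-\ell H^2/2}(1-P)H_A\psi .
\]
This is small, because $\norm{(1-P)H_A\psi}\le\gamma^{-1}\norm{[H,H_A]}$.

In the second formula for $G_A$, restrict to $|t|\le T_\ell$ and replace $\tau_u$ by $\tau_u^{\lfloor\ell/2\rfloor}$. By \eqref{eq: LRloc} the change is small. The resulting self-adjoint operator $G_A'$ is supported in $A\cap B_{3\ell}$ and has norm at most $C\ell|B_{3\ell}|$. The operator $H_A-G'_A-\kappa_A$ is supported in $A$, so it has the same small norm on $\varphi$ as on $\psi$. Define $H_F$, $G_F'$ and $\kappa_F$ in the same way, and set
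\[
V=\sum_{d(x,B)\le2\ell}\Phi_x+G'_A+G'_F .
\]
Then $V$ is supported in $B_{3\ell}$, and for a suitable real $\kappa$
\[
H-V-\kappa=(H_A-G_A'-\kappa_A)+(H_F-G'_F-\kappa_F).
\]
Lemma \ref{lem: local} now gives a contraction $R$, supported in $B_{4\ell}$, for which $P\varphi-R\varphi$ is small.

\emph{Clustering.} Let $Z$ be supported in $X\cup Y$, with $\norm Z\le1$. This set is at distance more than $5\ell$ from $B$, so $Z$ commutes with $R$. Up to a small error,
\[
p\,\av{\psi,Z\psi}=\av{P\varphi,ZP\varphi}\simeq\av{\varphi,R^*RZ\varphi}=\av{\Psi,(W^*R^*RW)Z\Psi}.
\]
On the right, $Z$ acts on $X$ in the first copy and on $Y$ in the second. The operator $W^*R^*RW$ acts on $B_{4\ell}\cup F$ in the first copy and on $A\cup B_{4\ell}$ in the second. In each copy these supports are at distance at least $\ell$. Moreover $|\partial X|+|\partial Y|\le Ca^2|X_{a+w}|$. By Lemma \ref{lem: cluster} for the two copies, the right side equals $\norm{R\varphi}^2\tr(\rho_X\otimes\rho_Y)Z$ up to a small error. Finally, $\norm{R\varphi}^2-p$ is small. Divide by $p$, use \eqref{eq: overlap}, and take the supremum over $Z$.
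\end{proof}

It follows that two independent pieces of the ground state can be joined by a channel that acts only on their ends.

\begin{proposition}\label{prop: join}
Let $h$ be an integer with $N\le\Theta h$ and $L\ge21h$. Let $X,B,X'$ be consecutive slabs of $9h$, $b$ and $9h$ rows, where $h\le b\le2h$. There is a channel $\caE$ from $B_h\setminus B$ to $B_h$ such that
\begin{equation}\label{eq: join}
\norm{\caE(\rho_X\otimes\rho_{X'})-\rho_{XBX'}}_1\le C\e^{-ch}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop: decouple} to $X$ and to $B$, with $a=w=\lfloor h/3\rfloor$. By Theorem \ref{thm: collar}, the mutual information in the exponent is at most $Ch^{1-\epsilon}$. Put $Y=\Lambda\setminus B_h$ and note that $X'\subset\Lambda\setminus X_h$. We obtain
\begin{equation}\label{eq: two}
\norm{\rho_{XX'}-\rho_X\otimes\rho_{X'}}_1+\norm{\rho_{BY}-\rho_B\otimes\rho_Y}_1\le C\e^{-ch}.
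\end{equation}
By the second estimate and Uhlmann's theorem, an isometry from the collar $B_h\setminus B$ into a product $\caK_1\otimes\caK_2$ takes $\psi$ to within $C\e^{-ch}$ of a product vector $\chi_{B\caK_1}\otimes\chi'_{\caK_2Y}$. Define $\caE$ in three steps: apply this isometry, replace $\caK_1$ by $B\caK_1$ in the state $\chi$, and apply a channel that inverts the isometry on its range. Then $\caE(\rho_{\Lambda\setminus B})$ is within $C\e^{-ch}$ of $|\psi\rangle\langle\psi|$. Restrict to $XBX'$ and use the first estimate in \eqref{eq: two}.
\end{proof}

\subsection{Changing the Length of the Torus}

Let $\omega$ be a translation invariant state on $N\times L$, and let $\omega^{(m)}$ be its restriction to $m$ consecutive rows. We call $\omega$ \emph{$(h,\varepsilon)$-joinable} if, for each $b\in\{h,\dots,2h\}$, there is a channel $\caE_b$ as in Proposition \ref{prop: join} with
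\[
\norm{\caE_b(\omega^{(9h)}\otimes\omega^{(9h)})-\omega^{(18h+b)}}_1\le\varepsilon .
\]
This property involves only $\omega^{(20h)}$.

\begin{proposition}\label{prop: resize}
If $\omega$ is $(h,\varepsilon)$-joinable and $L'\ge121h$, then there is a state $\sigma$ on $N\times L'$ whose restriction to any $8h$ consecutive rows is within $\varepsilon$ of $\omega^{(8h)}$ in trace norm.
\end{proposition}

\begin{proof}
The integer $k=\lfloor L'/11h\rfloor$ is at least $11$, so $11hk\le L'\le12hk$. We can therefore divide the rows of $N\times L'$ into $k$ segments of $10h$ rows, separated by $k$ holes of between $h$ and $2h$ rows. Prepare the segments independently in the state $\omega^{(10h)}$. Fill each hole with the appropriate $\caE_b$, which acts on the $h$ rows on either side of it. These channels act on disjoint zones, separated by stretches of $8h$ untouched rows. Let $\sigma$ be the result.

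Any $8h$ consecutive rows lie in the union of one zone and the two adjacent stretches. The other channels act outside this union. Hence $\sigma$ restricts there to $\caE_b(\omega^{(9h)}\otimes\omega^{(9h)})$.
\end{proof}

The error does not grow with $L'$, and $L'$ may be larger or smaller than $L$. Using both possibilities gives the main result.

\begin{theorem}\label{thm: main}
Let the interaction be translation invariant, and let $N\le\Theta L$ and $L\le L'$. If the Hamiltonian on $N\times L$ is uniquely gapped, then
\begin{equation}\label{eq: onesided}
e(N,L')\le e(N,L)+C\e^{-cL}.
\end{equation}
Suppose that the Hamiltonian on $N\times L'$ is uniquely gapped as well. Then the two ground states $\psi,\psi'$ satisfy
\begin{equation}\label{eq: main}
\bigl|\av{\psi,A\psi}-\av{\psi',A\psi'}\bigr|\le C\norm A\,\e^{-cL}
\end{equation}
for every $A$ supported in a slab of at most $L/20$ rows. In particular, $|e(N,L)-e(N,L')|\le C\e^{-cL}$.
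\end{theorem}

\begin{proof}
Put $h=\lfloor L/121\rfloor$. For large $L$ we have $N\le122\Theta h$ and $8h\ge L/20\geq 2r+1$. A unique ground state is translation invariant. By Proposition \ref{prop: join}, $\psi$ is therefore $(h,\varepsilon)$-joinable with $\varepsilon=C\e^{-cL}$. Proposition \ref{prop: resize} gives a trial state on $N\times L'$ in which every $\Phi_x$ has expectation at most $e(N,L)+J\varepsilon$. This proves \eqref{eq: onesided}.

Under the second hypothesis, $\psi'$ is $(h,\varepsilon)$-joinable too. Let $\sigma$ be the state that Proposition \ref{prop: resize} produces from $\psi'$ on the shorter torus $N\times L$, and let $H$ be the Hamiltonian of that torus. By the gap and \eqref{eq: onesided},
\[
\gamma\bigl(1-\av{\psi,\sigma\psi}\bigr)\le\tr\sigma H-E(N,L)\le NL\bigl(e(N,L')+J\varepsilon-e(N,L)\bigr)\le C\e^{-cL}.
\]
Hence $\norm{\sigma-|\psi\rangle\langle\psi|}_1\le C\e^{-cL}$. On any $8h$ consecutive rows, $\sigma$ is within $\varepsilon$ of $\psi'$. This proves \eqref{eq: main}, and the last claim is the case $A=\Phi_0$.
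\end{proof}

\section{Applications}\label{sec: applications}

Fix a translation invariant interaction on $\bbZ^\nu$ and integers $L_1<L_2<\dots$ with $L_{k+1}\le\Theta L_k$. One may think of all large integers, all large even integers, or the powers of two. Let $\Lambda_k=\bbZ_{L_k}^\nu$. By the \emph{tori of the sequence} we mean the $\Lambda_k$ and, if $\nu=2$, also the tori $L_k\times L_{k+1}$.

\subsection{Systems with a Unique Ground State}

\begin{theorem}\label{thm: unique}
Suppose that the Hamiltonian is uniquely gapped on all tori of the sequence. Let $\psi_k$ and $E_k$ be the ground state and its energy on $\Lambda_k$. There is a translation invariant state $\omega$ on $\bbZ^\nu$ such that
\begin{equation}\label{eq: limit}
\bigl|\av{\psi_k,A\psi_k}-\omega(A)\bigr|\le C\norm A\,\e^{-cL_k}
\end{equation}
for every $A$ supported in a cube of side at most $L_k/20$. Moreover,
\begin{equation}\label{eq: energy}
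\bigl|E_k-L_k^\nu\,e_\infty\bigr|\le C\e^{-cL_k}.
\end{equation}
For $\nu=1$ the condition $L_{k+1}\le\Theta L_k$ is not needed.
\end{theorem}

\begin{proof}
For $\nu=1$, apply Theorem \ref{thm: main} with $N=1$, $L=L_k$ and $L'=L_{k+1}$. For $\nu=2$, apply it first to $L_k\times L_k$ and $L_k\times L_{k+1}$. Then exchange the roles of rows and columns, and apply it to $L_k\times L_{k+1}$ and $L_{k+1}\times L_{k+1}$.

In either case, the expectations of $A$ in $\psi_k$ and $\psi_{k+1}$ differ by at most $C\norm A\e^{-cL_k}$. Since $\sum_{j\ge k}\e^{-cL_j}\le C\e^{-cL_k}$, the states converge and \eqref{eq: limit} holds. The choice $A=\Phi_0$ gives $\omega(\Phi_0)=e_\infty$ and, after absorbing the factor $L_k^\nu$, \eqref{eq: energy}.
\end{proof}

Thus the total energy contains no surface term, constant term or power-law correction. The theorem also has a computational consequence. To find $e_\infty$, or $\omega(A)$ for a fixed local $A$, to accuracy $\varepsilon$, it suffices to diagonalize a torus of the sequence with side $O(\log(1/\varepsilon))$. In two dimensions this takes time $\exp O(\log^2(1/\varepsilon))$, whereas the energy density of a general translation invariant interaction is very hard to compute \cite{WC}. For the energy density of gapped chains, a polynomial-time algorithm was given in \cite{Hu}.

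\subsection{Systems with a Local Order Parameter}

We now allow $D$ low-lying states, as in a phase with a broken discrete symmetry. No symmetry is assumed. Let $M$ be a fixed self-adjoint operator with $\norm M\le1$, supported within distance $r$ of the origin, and let $M_x$ be its translates. Fix $0<\eta\le1$ and set
\[
\alpha=(2/\eta)^D,\qquad\lambda=\gamma/(25\alpha^2),\qquad\delta_0=\lambda/10 .
\]
We impose two conditions on a torus with ground state energy $E$.
\begin{itemize}
\item[(i)] The $D$ lowest eigenvalues lie in $[E,E+\delta_0]$ and all others in $[E+\gamma,\infty)$. The projection onto the former is denoted by $P$.
\item[(ii)] On the range of $P$, the eigenvalues $m_1<\dots<m_D$ of $PMP$ are at least $\eta$ apart, and $\norm{P(M_x-M)P}\le\eta/4$ for all $x$.
\end{itemize}
The last requirement says that the order is uniform in space. For periodic order one first enlarges the unit cell. Let $\varphi_1,\dots,\varphi_D$ be the normalized eigenvectors of $PMP$ in the range of $P$, and write $\av A_i=\av{\varphi_i,A\varphi_i}$. Constants may now also depend on $D$ and $\eta$.

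\begin{theorem}\label{thm: broken}
Suppose that \textup{(i)} and \textup{(ii)} hold on all tori of the sequence. For each $i$, the states $\varphi_i$ on $\Lambda_k$ converge to a translation invariant state on $\bbZ^\nu$, with the bound \eqref{eq: limit}. Each of the $D$ lowest eigenvalues on $\Lambda_k$ is within $C\e^{-cL_k}$ of $L_k^\nu e_\infty$. In particular, their splitting is at most $C\e^{-cL_k}$.
\end{theorem}

Theorem \ref{thm: collar} does not apply to $H$ in this situation. We get around this by adding an impurity that selects one phase, and by showing that its influence is exponentially local.

In the rest of this subsection, the tori have between $L$ and $\Theta L$ rows, and $N\le\Theta L$. We write $\approx$ for equality up to $C\e^{-cL}$ in the appropriate norm, so that polynomial factors are harmless. Put $h=\lfloor L/121\rfloor$ and $e_i=\av{\Phi_0}_i$.

\begin{lemma}\label{lem: sectors}
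Assume \textup{(i)} and \textup{(ii)}. Let $A,B$ have norm at most one, with $B$ supported in a slab of at most $L/3$ rows.
\begin{itemize}
\item[(a)] Every translation $U_x$ satisfies $U_x\varphi_i\approx z\varphi_i$ for some phase $z$.
\item[(b)] $PB\varphi_i\approx\av B_i\varphi_i$, and $H\varphi_i\approx|\Lambda|e_i\varphi_i$.
\item[(c)] $\av{AB}_i\approx\av A_i\av B_i$ if the supports are at distance at least $h$.
\item[(d)] The translation average of the state $\varphi_i$ is $(h,C\e^{-cL})$-joinable.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\hat B=PBP$. If the support of $B$ is at distance at least $L/5$ from that of $M$, then Lemma \ref{lem: cluster} gives $\hat M\hat B\approx PMBP\approx\hat B\hat M$. Since the $m_i$ are $\eta$-separated, it follows that
\begin{equation}\label{eq: diag}
\av{\varphi_j,B\varphi_i}\approx0\qquad(j\ne i).
\end{equation}

(a) Suppose first that $x$ is at least a quarter of the way around the torus from the origin, in the direction across the rows and up to rounding. By \eqref{eq: diag}, $\hat M_x$ is approximately diagonal. By (ii), its $j$-th diagonal entry is at least $3\eta/4$ away from $m_i$ for $j\neq i$. As $U_x\varphi_i$ is an eigenvector of $\hat M_x$ with eigenvalue $m_i$, its components along these $\varphi_j$ are $\approx0$. Every translation is a product of two translations of this kind, which proves (a).

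(b) By (a) we may translate the slab to the side of the torus opposite the origin. Then \eqref{eq: diag} gives the first claim. The second follows from $H\varphi_i=\sum_xP\Phi_x\varphi_i$ and (a).

(c) Combine Lemma \ref{lem: cluster} with (b).

(d) For $j\ne i$, choose sites $x_j$ in the column of the origin, spaced by a large constant $r_0$. Define the self-adjoint operator
\[
Q=\prod_{j\ne i}\frac{M_{x_j}-m_j}{m_i-m_j},\qquad\norm Q\le\alpha .
\]
By (a), $\hat M_x\approx\hat M$ for all $x$. Repeated use of Lemma \ref{lem: cluster} therefore gives $\norm{\hat Q-|\varphi_i\rangle\langle\varphi_i|}\le1/10$, once $r_0$ and $L$ are large.

Consider $\tilde H=H-E-\lambda Q$, which is a local Hamiltonian with a larger, but still constant, range. We have $\av{\tilde H}_i\le\delta_0-0.9\lambda=-0.8\lambda$. For a unit vector $\chi\perp\varphi_i$, with $u=\norm{(1-P)\chi}$,
\[
\av{\chi,\tilde H\chi}\ge\gamma u^2-0.1\lambda-3\lambda\alpha u\ge-0.1\lambda-\frac{9\lambda^2\alpha^2}{4\gamma}\ge-0.2\lambda .
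\]
By the min-max principle, $\tilde H$ has a unique ground state $\tilde\psi$, with a gap of at least $0.6\lambda$. Put $p=|\av{\tilde\psi,\varphi_i}|^2$. Since $\tilde H\ge-\lambda\alpha$, we get $-0.8\lambda\ge-p\lambda\alpha-0.2\lambda$, and so $p\ge0.6/\alpha$.

By (b), $\varphi_i$ is an approximate eigenvector of $\tilde H+\lambda Q$. Apply Lemma \ref{lem: local} to $\tilde H$, with $V=-\lambda Q$ and $\ell=\lfloor L/10\rfloor$. It gives $\av{\tilde\psi,\varphi_i}\tilde\psi\approx R\varphi_i$, with $R$ supported within distance $L/10+C$ of the origin. Let $Z$ have norm at most one and be supported in the slab of $20h$ rows opposite the origin. By (c),
\[
p\,\av{\tilde\psi,Z\tilde\psi}\approx\av{R^*RZ}_i\approx\av{R^*R}_i\av Z_i\approx p\,\av Z_i .
\]
Thus $\tilde\psi$ and $\varphi_i$ agree on this slab up to $C\e^{-cL}$. Apply Proposition \ref{prop: join} to $\tilde\psi$ inside the slab, and use (a) to pass to the translation average of $\varphi_i$.
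\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: broken}]
Let $\Lambda=N\times L$ and $\Lambda'=N\times L'$, with $L\le L'\le\Theta L$, both satisfy (i) and (ii). Primes refer to $\Lambda'$. We claim that $\varphi_i$ and $\varphi'_i$ agree on slabs of $8h$ rows, up to $C\e^{-cL}$.

By Lemma \ref{lem: sectors}(b), the low eigenvalues on $\Lambda$ are $\approx|\Lambda|e_j$, $j=1,\dots,D$, and likewise on $\Lambda'$. Carry the state $\varphi_j$ with the smallest $e_j$ over to $\Lambda'$, using Lemma \ref{lem: sectors}(d) and Proposition \ref{prop: resize}. This gives $E'/|\Lambda'|\le E/|\Lambda|+C\e^{-cL}$. Since $|\Lambda|\le|\Lambda'|$, (i) then yields
\begin{equation}\label{eq: inband}
|\Lambda|e_i'\le E+\delta_0+C\e^{-cL}\qquad\text{for every } i .
\end{equation}

Fix $i$, and let $\sigma$ be the state on $\Lambda$ built from $\varphi_i'$ by Proposition \ref{prop: resize}. We first show that $\sigma$ has almost no weight above the gap. On either torus put $\bar\Phi_x=\int g_h(t)\tau_t(\Phi_x)\,\d t$. On $\Lambda'$, Lemma \ref{lem: sectors}(b) gives
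\[
\bar\Phi_0\varphi_i'\approx\e^{-h(H'-|\Lambda'|e_i')^2/2}\,\Phi_0\varphi_i'\approx e_i'\varphi_i' .
\]
In the last step we used that $P'\Phi_0\varphi'_i\approx e_i'\varphi_i'$, and that $H'-|\Lambda'|e_i'\ge\gamma/2$ on the range of $1-P'$.

By \eqref{eq: LRloc}, $\bar\Phi_0$ is $\approx$ an operator supported within distance $h+r$ of the origin, and this operator is the same on both tori. Hence $\tr\sigma(\bar\Phi_x-e_i')^2\approx0$ for all $x\in\Lambda$. On $\Lambda$ we have $\sum_x\bar\Phi_x=H$. The Cauchy--Schwarz inequality therefore gives
\[
\tr\sigma\bigl(H-|\Lambda|e_i'\bigr)^2\approx0 .
\]
By \eqref{eq: inband}, $H-|\Lambda|e'_i\ge\gamma/2$ on the range of $1-P$. It follows that $\sigma\approx P\sigma P$.

By Lemma \ref{lem: sectors}(b), on slabs of $8h$ rows $\sigma$ is thus $\approx$ the mixture of the states $\varphi_j$ with weights $p_j=\av{\varphi_j,\sigma\varphi_j}$. Let $y$ lie $4h$ rows above the origin, and evaluate $(M-m_i')(M_y-m_i')$ in $\sigma$. By parts (a) and (c) of the lemma, the value is $\approx0$ when computed from $\varphi_i'$. It is $\approx\sum_jp_j(m_j-m_i')^2$ when computed from the mixture. At most one $m_j$ is closer than $\eta/2$ to $m_i'$. For this $j$ we must have $p_j\approx1$ and $m_j\approx m_i'$. This holds for every $i$, and both lists consist of $D$ increasing, $\eta$-separated numbers. So $j=i$, and the claim is proved.

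We now move along the sequence of tori as in the proof of Theorem \ref{thm: unique}. This gives the convergence of each $\varphi_i$, with the bound \eqref{eq: limit}. The limits are translation invariant by Lemma \ref{lem: sectors}(a). In particular, the number $e_i$ for $\Lambda_k$ is within $C\e^{-cL_k}$ of a limit $e_i^\infty$. By (i), $L_k^\nu|e_i-e_j|\le\delta_0+C\e^{-cL_k}$ for all $k$. Hence all the $e_i^\infty$ coincide, and their common value is $e_\infty$. The low eigenvalues are $\approx L_k^\nu e_i$, which finishes the proof.
\end{proof}

\section{Simple Examples on the Role of the Hypotheses}\label{sec: examples}

The following examples are chains. Uncoupled copies of them give two-dimensional examples.

First, the corrections need not be smaller than exponential. The AKLT chain is uniquely gapped on large rings \cite{AKLT}. Its transfer matrix has the eigenvalue $1$ and the threefold eigenvalue $z=-1/3$, and on a ring of length $L$
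\[
\av{S^3_0S^3_1}=-\frac49\cdot\frac{1+9z^L}{1+3z^L}.
\]
The distance from the limit is of order $3^{-L}$.

Second, the inequality \eqref{eq: onesided} cannot be reversed without a gap at the larger size. Let $n$ be odd, and take classical spins with values $0,+,-$. Give a neighbouring pair the energy $0$ if it is $(0,0)$, the energy $-1/n$ if it is $(+,-)$ or $(-,+)$, and the energy $2$ otherwise. On a ring of odd length $L\le n$, every configuration other than the constant $0$ contains a pair of energy $2$, and so has energy at least $1$. All these rings are uniquely gapped, with constants independent of $n$, and $e(1,L)=0$. But $e_\infty=-1/n$. At $L=n$ the energy per site is therefore wrong by $1/L$.

Third, periodic boundary conditions matter. Take Ising spins with the pair energy $4\delta_{s,s'}+s'-s$ on the open chain $\{-k+1,\dots,k\}$. The terms $s'-s$ sum to $s_k-s_{-k+1}$. The unique ground state is the alternating configuration with $s_{-k+1}=1$, and the gap is $4$ for every $k$. The spin at the origin equals $(-1)^{k-1}$, so these ground states do not converge. On rings of even length the same interaction has two ground states, and Theorem \ref{thm: broken} applies once the unit cell is doubled.

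\begin{thebibliography}{99}

\bibitem{AKLT} I.~Affleck, T.~Kennedy, E.~H.~Lieb, and H.~Tasaki, \emph{Valence bond ground states in isotropic quantum antiferromagnets}. Comm.~Math.~Phys.~\textbf{115}, 477--528 (1988)

\bibitem{BDFW} S.~Bachmann, Z.~Du, M.~Fraas, and T.~Wessel, \emph{Gaussian filters in quantum lattice systems: Applications to spectral flow, local perturbations, clustering, and the quantum Hall effect}. Preprint (2025)

\bibitem{BCLPW} J.~Bausch, T.~S.~Cubitt, A.~Lucia, D.~P\'erez-Garc\'ia, and M.~M.~Wolf, \emph{Size-driven quantum phase transitions}. Proc.~Natl.~Acad.~Sci.~\textbf{115}, 19--23 (2018)

\bibitem{BK} C.~Borgs and R.~Koteck\'y, \emph{A rigorous theory of finite-size scaling at first-order phase transitions}. J.~Stat.~Phys.~\textbf{61}, 79--119 (1990)

\bibitem{BrKa} F.~G.~S.~L.~Brand\~ao and M.~J.~Kastoryano, \emph{Finite correlation length implies efficient preparation of quantum thermal states}. Comm.~Math.~Phys.~\textbf{365}, 1--16 (2019)

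\bibitem{DS} W.~De Roeck and M.~Sch\"utz, \emph{Local perturbations perturb --exponentially-- locally}. J.~Math.~Phys.~\textbf{56}, 061901 (2015)

\bibitem{FNW} M.~Fannes, B.~Nachtergaele, and R.~F.~Werner, \emph{Finitely correlated states on quantum spin chains}. Comm.~Math.~Phys.~\textbf{144}, 443--490 (1992)

\bibitem{HMNS} E.~Hamza, S.~Michalakis, B.~Nachtergaele, and R.~Sims, \emph{Approximating the ground state of gapped quantum spin systems}. J.~Math.~Phys.~\textbf{50}, 095213 (2009)

\bibitem{H07} M.~B.~Hastings, \emph{An area law for one-dimensional quantum systems}. J.~Stat.~Mech.~P08024 (2007)

\bibitem{HK} M.~B.~Hastings and T.~Koma, \emph{Spectral gap and exponential decay of correlations}. Comm.~Math.~Phys.~\textbf{265}, 781--804 (2006)

\bibitem{Hu} Y.~Huang, \emph{Computing energy density in one dimension}. arXiv:1505.00772 (2015)

\bibitem{KT} T.~Koma and H.~Tasaki, \emph{Symmetry breaking and finite-size effects in quantum many-body systems}. J.~Stat.~Phys.~\textbf{76}, 745--803 (1994)

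\bibitem{LR} E.~H.~Lieb and D.~W.~Robinson, \emph{The finite group velocity of quantum spin systems}. Comm.~Math.~Phys.~\textbf{28}, 251--257 (1972)

\bibitem{Lu} M.~L\"uscher, \emph{Volume dependence of the energy spectrum in massive quantum field theories. I}. Comm.~Math.~Phys.~\textbf{104}, 177--206 (1986)

\bibitem{NS} B.~Nachtergaele and R.~Sims, \emph{Locality estimates for quantum spin systems}. In: New Trends in Mathematical Physics, 591--614, Springer (2009)

\bibitem{OA1} OpenAI, \emph{A two-dimensional area law from a global spectral gap}. Preprint, github.com/openai/math (24 September 2026)

\bibitem{OA2} OpenAI, \emph{Polynomial PEPS approximation of gapped square-grid ground states}. Preprint, github.com/openai/math (24 September 2026)

\bibitem{SM} B.~Swingle and J.~McGreevy, \emph{Renormalization group constructions of topological quantum liquids and beyond}. Phys.~Rev.~B \textbf{93}, 045127 (2016)

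\bibitem{U} A.~Uhlmann, \emph{The ``transition probability'' in the state space of a $*$-algebra}. Rep.~Math.~Phys.~\textbf{9}, 273--279 (1976)

\bibitem{WH} Z.~Wang and K.~R.~A.~Hazzard, \emph{Locality of gapped ground states in systems with power-law-decaying interactions}. PRX Quantum \textbf{4}, 020348 (2023)

\bibitem{W} H.~Watanabe, \emph{Insensitivity of bulk properties to the twisted boundary condition}. Phys.~Rev.~B \textbf{98}, 155137 (2018)

\bibitem{WC} J.~D.~Watson and T.~S.~Cubitt, \emph{Computational complexity of the ground state energy density problem}. Proc.~54th ACM Symposium on Theory of Computing (2022)

\bibitem{Y} D.~A.~Yarotsky, \emph{Ground states in relatively bounded quantum perturbations of classical lattice systems}. Comm.~Math.~Phys.~\textbf{261}, 799--819 (2006)

\end{thebibliography}

\end{document}
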